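\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\theoremstyle{change}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\nobreak\hfill$\square$\bigskip}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\lk}{\mathrm{l}}
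\newcommand{\TD}{T^{\Delta}}
\newcommand{\DD}{D^{\Delta}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\un}{\mathbf{1}}

\title{Counterexamples to the picky conjecture and to the Malle--Navarro inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Fix a prime $p$. If a $p$-element $x$ of a finite group $G$ lies in only one Sylow $p$-subgroup $P$, the picky conjecture of Moret\'o and Rizo predicts that $G$ and $N_G(P)$ have equally many irreducible characters that do not vanish at $x$. We show that this is false for every $p$, and that the ratio of the two numbers can be arbitrarily large or arbitrarily small. Their subnormalizer conjecture is therefore false as well. The failure occurs even when the blocks involved are functorially equivalent over $\ZZ$. We also disprove the two inequalities for blocks conjectured by Malle and Navarro in 2006, the first for every prime and the second for $p=2$. Both already fail for solvable groups.
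\end{abstract}

\section{Introduction}

Throughout, $p$ is a prime and $k$ is an algebraically closed field of characteristic $p$. Bouc and Y\i lmaz \cite{BY} attach a diagonal $p$-permutation functor to each block of a finite group, and call two blocks functorially equivalent when their functors are isomorphic. Boltje, Bouc and Y\i lmaz restated Alperin's weight conjecture in these terms \cite{BBY1}. In \cite{BBY2} they described the functor category by means of $\DD$-pairs, with the aim of reading invariants of blocks off $p$-groups and their $p'$-automorphisms. A proof of the numerical weight conjecture has since appeared in the preprint \cite{OAI}, which we do not use. One now wants to know how much more of the ordinary character theory of a block is under local control. Two groups of conjectures give precise answers to this question. The purpose of this paper is to show that both answers are wrong.

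The first group concerns character values. For $x\in G$, write $\Irr^x(G)$ for the set of irreducible characters of $G$ that do not vanish at $x$. A $p$-element $x$ is {\em picky} if it lies in exactly one Sylow $p$-subgroup $P$. The {\em picky conjecture} of Moret\'o and Rizo asks for a bijection $\Irr^x(G)\to\Irr^x(N_G(P))$ that preserves the $p$-parts of the degrees and the fields generated by the values at $x$. Their {\em subnormalizer conjecture} asks the same for an arbitrary $p$-element, with $N_G(P)$ replaced by the subnormalizer of $x$. These statements extend the McKay conjecture to characters of arbitrary degree. They were proposed as an answer to what Alperin called the main problem of block theory, the search for local rules for character values. See \cite{Mo1} and \cite{Mo2} for the conjectures and the evidence in their favor. Both conjectures imply, for picky $x$, that
\begin{equation}\label{eqn picky}
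|\Irr^x(G)|=|\Irr^x(N_G(P))|\,.
\end{equation}

The second group concerns the numbers $\kk(B)$, $\kk_0(B)$ and $\lk(B)$ of irreducible characters, height zero characters and simple modules of a block $B$ with defect group $D$. Malle and Navarro \cite{MN} proposed the inequalities
\begin{equation}\label{eqn MN1}
\kk(B)\le \kk_0(B)\cdot\kk(D')
\end{equation}
and
\begin{equation}\label{eqn MN2}
\kk(B)\le \lk(B)\cdot\kk(D)\,,
\end{equation}
and proved them for normal $D$. They have been checked for many blocks of quasi-simple groups \cite{Ma}, and Kessar, Linckelmann, Lynd and Semeraro conjectured them for all saturated fusion systems \cite{KLLS}.

Our main result, proved in Section~\ref{sec main}, is that (\ref{eqn picky}) fails for every prime, in both directions and by arbitrarily large factors. For each power $q$ of $p$, the group $\GU_3(q)\wr C_{q+1}$ is a counterexample. For $q=2$ it is solvable, and the two sides of (\ref{eqn picky}) are $2516$ and $2876$. In Section~\ref{sec MN} we show that (\ref{eqn MN1}) fails for every prime and that (\ref{eqn MN2}) fails for $p=2$, again by arbitrarily large factors. These examples are solvable groups with a single block, built from one $\DD$-pair. Section~\ref{sec functorial} gives a criterion for lifting a stable functorial equivalence over $\ZZ$. It shows that the blocks of maximal defect of $\GU_3(q)\wr C_{q+1}$, taken together, are functorially equivalent over $\ZZ$ to those of the Sylow normalizer. So an isomorphism of functors, even an integral one, does not control the zeros of characters.

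The tools are classical: Clifford theory and Ennola's character table of $\GU_3(q)$. The unitary groups themselves were examined in connection with the picky conjecture in \cite[Section~3.3]{Mo2}. The new point is that wreath products turn small discrepancies in a group that satisfies the conjectures into violations. We obtain nothing on the conjectures of Brou\'e and Dade, and we leave (\ref{eqn MN2}) open for odd $p$.

\begin{notation}
For a finite group $H$ we write $\kk(H)$ for the number of its irreducible characters, $\kk_{p'}(H)$ for the number of those of degree prime to $p$, and $H'$ for its derived subgroup. In $H\wr C_n=H^n\rtimes C_n$, the cyclic group $C_n$ permutes the $n$ factors regularly. The iterated wreath product of $j$ copies of $C_p$, acting on $p^j$ points, is denoted by $W_j$.
\end{notation}

%%%%%%%%%%%%%%%%%%%%% SECTION 2 %%%%%%%%%%%%%%%%%%%%%

\section{Characters of wreath products}

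This section collects the Clifford theory that we need. We write the irreducible characters of $H^n$ as tuples $\theta=(\theta_1,\ldots,\theta_n)$, and we denote by $C_\theta$ the stabilizer of $\theta$ in $C_n$.

\begin{lemma}\label{lem wreath}
Let $H$ be a finite group and $n\ge1$.

\smallskip
{\rm (a)} Exactly $|C_\theta|$ irreducible characters of $H\wr C_n$ lie over a given $\theta\in\Irr(H^n)$. Each of them restricts to $H^n$ as the sum of the distinct conjugates of $\theta$.

\smallskip
{\rm (b)} Let $g,h\in H$ and $x=(g,h,\ldots,h)\in H^n$. Set
\[
\sigma(\theta):=\sum_{i=1}^n\theta_i(g)\prod_{j\neq i}\theta_j(h)\,.
\]
Then
\[
|\Irr^x(H\wr C_n)|=\frac1n\sum_{\sigma(\theta)\neq0}|C_\theta|^2\,.
\]
\end{lemma}

\begin{proof}
Since $C_\theta$ is cyclic, $\theta$ extends to $H^n\rtimes C_\theta$, and it does so in $|C_\theta|$ ways. Inducing these extensions gives the irreducible characters over $\theta$; see \cite[(6.11), (6.17), (11.22)]{Is}. This proves (a). Each of these characters takes the value $\sigma(\theta)/|C_\theta|$ at $x$. As the orbit of $\theta$ has length $n/|C_\theta|$, Part~(b) follows.
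\end{proof}

\begin{corollary}\label{cor wreath}
Set $\varphi(y):=(y^p-y)/p+py$. For every finite group $H$ one has
\[
\kk(H\wr C_p)=\varphi(\kk(H))\quad\text{and}\quad \kk_{p'}(H\wr C_p)=p\cdot\kk_{p'}(H)\,.
\]
\end{corollary}

\begin{proof}
Each constant tuple has $p$ extensions. The other tuples form orbits of length $p$, and each such orbit gives one character, of degree divisible by $p$.
\end{proof}

\begin{remark}\label{rem standard}
We will use two more standard facts.

\smallskip
(a) If $K\le H$, then $\kk(K)\le[H:K]\,\kk(H)$ and $\kk(H)\le[H:K]\,\kk(K)$; see \cite{Ga}.

\smallskip
(b) A $p$-solvable group $H$ with $O_{p'}(H)=1$ has only one $p$-block $B$; see \cite[Theorem~10.20]{Na}. Its defect groups are the Sylow $p$-subgroups of $H$. One has $\kk(B)=\kk(H)$ and $\kk_0(B)=\kk_{p'}(H)$, and $\lk(B)$ is the number of $p$-regular classes of $H$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%% SECTION 3 %%%%%%%%%%%%%%%%%%%%%

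\section{The groups $\GU_3(q)$}

All our examples start from the three-dimensional unitary groups. Here we record their local structure and the values of their characters on $p$-elements.

\begin{notation}\label{not unitary}
Let $q$ be a power of $p$ and let $X:=\GU_3(q)$, defined by the antidiagonal hermitian form. The upper unitriangular matrices in $X$ form a Sylow $p$-subgroup $U$ of order $q^3$. Distinct conjugates of $U$ intersect trivially. One has $N:=N_X(U)=U\rtimes T$, where
\[
T=\{\diag(a,b,a^{-q})\mid a,b\in\FF_{q^2}^\times,\ b^{q+1}=1\}\,.
\]
The element $\diag(a,b,a^{-q})$ acts on $U/U'\cong\FF_{q^2}$ as multiplication by $ab^{-1}$, and on $U'=Z(U)\cong\FF_q$ as multiplication by $a^{q+1}$. The group $U$ has $q^2$ linear characters. Its other irreducible characters have degree $q$ and vanish outside $U'$, and there is one of them over each non-trivial character of $U'$.

We fix a transvection $t\in U'\smallsetminus\{1\}$ and a regular unipotent element $r\in U\smallsetminus U'$. If $\theta$ is an irreducible character of $X$ or of $N$ with $\theta(t)\neq0$, we call
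\[
s(\theta):=\theta(r)/\theta(t)
\]
the {\em slope} of $\theta$.
\end{notation}

The group $X$ has $q^2(q+1)$ classes of $p$-regular elements. By \cite{En}, its irreducible characters are the following.
\[
\begin{array}{c|c|c|c}
\theta(1)&\theta(t)&\theta(r)&\text{number of characters}\\ \hline
1&1&1&q+1\\
q^3+1&1&1&(q+1)(q^2-q-2)/2\\
q^2-q+1&1-q&1&(q+1)q\\
(q-1)(q^2-q+1)&2q-1&-1&(q+1)q(q-1)/6\\
(q+1)(q^2-1)&-(q+1)&-1&(q+1)q(q-1)/3\\
q^2-q&-q&0&q+1\\
q(q^2-q+1)&q&0&(q+1)q\\
q^3&0&0&q+1
\end{array}
\]

\begin{lemma}\label{lem slopes}
Let $H\in\{X,N\}$.

\smallskip
{\rm (a)} If $\theta\in\Irr(H)$ vanishes at $t$, then it vanishes at $r$.

\smallskip
{\rm (b)} The group $H$ has $(q+1)^2$ irreducible characters of slope $0$, and $(q+1)q^2$ of non-zero slope. Every non-zero slope lies in $1+q\ZZ_{(p)}$.

\smallskip
{\rm (c)} The non-zero slopes for $X$ are
\[
1,\qquad\frac1{1-q},\qquad\frac1{1-2q},\qquad\frac1{1+q}\,.
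\]
Their multiplicities are $q+1$ times $q(q-1)/2$, $q$, $q(q-1)/6$ and $q(q-1)/3$, respectively.

\smallskip
{\rm (d)} The non-zero slopes for $N$ are $1$ and $1/(1-q^2)$. Their multiplicities are $(q+1)(q^2-1)$ and $q+1$, respectively.
\end{lemma}

\begin{proof}
For $H=X$ all statements can be read off the table. Let $H=N$. Since $T$ is an abelian $p'$-group, each $\mu\in\Irr(U)$ extends to its stabilizer $UT_\mu$. So there are $|T_\mu|$ irreducible characters of $N$ over $\mu$, and each restricts to the sum of the conjugates of $\mu$.

There are three $T$-orbits on $\Irr(U)$. The trivial character gives $|T|=(q+1)(q^2-1)$ characters with $\theta(t)=\theta(r)=1$. The non-trivial linear characters form one orbit, with stabilizers of order $q+1$. They give $q+1$ characters with $\theta(t)=q^2-1$ and $\theta(r)=-1$. The characters of degree $q$ form one orbit, with stabilizers of order $(q+1)^2$. They give $(q+1)^2$ characters with $\theta(t)=-q$ and $\theta(r)=0$.
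\end{proof}

Recall from \cite{BBY2} that a $\DD$-pair $(L,u)$ consists of a finite $p$-group $L$ and an automorphism $u$ of $L$ of order prime to $p$, and that $L\langle u\rangle$ stands for $L\rtimes\langle u\rangle$.

\begin{lemma}\label{lem seed}
Let $q=p$, and let $u$ be the automorphism of $U$ induced by $\diag(1,b,1)$, where $b$ has order $p+1$. Then $(U,u)$ is a $\DD$-pair, the group $Y:=U\langle u\rangle$ satisfies $O_{p'}(Y)=1$, and
\[
\kk(U)=p^2+p-1,\qquad \kk(Y)=p^2+2p-1,\qquad\kk_{p'}(Y)=2p\,.
\]
\end{lemma}

\begin{proof}
The group $\langle u\rangle$ has order $p+1$ and acts faithfully on $U$, so $O_{p'}(Y)=1$. It permutes the $p^2-1$ non-trivial linear characters of $U$ freely, which gives $p-1$ irreducible characters of $Y$, of degree $p+1$. It centralizes $U'$, so it fixes the $p-1$ characters of degree $p$. Each of these has $p+1$ extensions to $Y$, and so does the trivial character.
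\end{proof}

For $p=2$ one has $U\cong Q_8$ and $Y\cong\SL_2(3)$.

%%%%%%%%%%%%%%%%%%%%% SECTION 4 %%%%%%%%%%%%%%%%%%%%%

\section{Functorial equivalence over $\ZZ$}\label{sec functorial}

The results of this section are needed only for the last part of Theorem~\ref{thm main}.

\begin{definition}
We consider pairs $\bA=(G,e)$, where $G$ is a finite group and $e$ is a central idempotent of $kG$. For $\bA=(G,e)$ and $\bB=(H,f)$, let $\TD(\bA,\bB)$ be the Grothendieck group, with respect to direct sums, of the $p$-permutation $(kGe,kHf)$-bimodules that are projective on either side. Its elements are the morphisms from $\bB$ to $\bA$ in a category whose composition is given by the tensor product. The projective bimodules span an ideal $\calI$ of this category.

Two pairs are {\em functorially equivalent over $\ZZ$} if they are isomorphic. They are {\em stably functorially equivalent over $\ZZ$} if they are isomorphic modulo $\calI$. See \cite[Section~2]{BBY1} for the translation into the language of functors.
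\end{definition}

\begin{lemma}\label{lem lifting}
Let $\pi,\pi'\colon\ZZ^l\to E$ be surjective homomorphisms onto a finite abelian $p$-group. Assume that the sublattice $\ker\pi$ of $\ZZ^l$ has an elementary divisor $d\le4$. Then $\pi'=\pi\Phi$ for some $\Phi\in\GL_l(\ZZ)$.
\end{lemma}

\begin{proof}
Choose a basis in which $\ker\pi=d\ZZ\oplus d_2\ZZ\oplus\cdots\oplus d_l\ZZ$, and extend $\pi$ and $\pi'$ to $\ZZ_p^l$. By the uniqueness of projective covers, $\pi'=\pi g$ for some $g\in\GL_l(\ZZ_p)$. If $v\in\ZZ_p^\times$ is congruent to $1$ modulo $d$, then we may replace $g$ by $\diag(v,1,\ldots,1)g$. Since $d\le4$, every unit of $\ZZ_p$ is congruent to $\pm1$ modulo $d$. So we may assume that $\det g=\pm1$. Reduction modulo $|E|$ maps $\SL_l(\ZZ)$ onto $\SL_l(\ZZ/|E|\ZZ)$. Hence some $\Phi\in\GL_l(\ZZ)$ is congruent to $g$ modulo $|E|$, and it has the required property.
\end{proof}

The next proof corrects a stable equivalence by projective bimodules. This idea is familiar from the construction of $p$-permutation equivalences, see \cite{Li}.

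\begin{theorem}\label{thm lifting}
Let $\bA=(G,e)$ and $\bB=(H,f)$ be stably functorially equivalent over $\ZZ$. Assume that $kGe$ and $kHf$ have the same number of simple modules, and that the Cartan matrix of $kHf$ has an elementary divisor $d\le4$. Then $\bA$ and $\bB$ are functorially equivalent over $\ZZ$.
\end{theorem}

\begin{proof}
Let $\un$ be the pair given by the trivial group. Then $P_\bA:=\TD(\bA,\un)$ and $P^\bA:=\TD(\un,\bA)$ are the Grothendieck groups of projective left and right $kGe$-modules. The composition $P^\bA\times P_\bA\to\TD(\un,\un)=\ZZ$ is given by the Cartan matrix. It therefore embeds $P^\bA$ into $L_\bA:=\Hom(P_\bA,\ZZ)$, and $E_\bA:=L_\bA/P^\bA$ is a finite $p$-group. We use the same notation for $\bB$.

A morphism $\gamma\in\TD(\bA,\bB)$ induces a map $\gamma^*\colon L_\bA\to L_\bB$, given by $\gamma^*(\phi)(a)=\phi(\gamma\circ a)$. This map sends $P^\bA$ into $P^\bB$. Composition identifies $P_\bA\otimes P^\bB$ with $\calI(\bA,\bB)$, and $(a\circ b)^*(\phi)=\phi(a)b$ for $a\in P_\bA$ and $b\in P^\bB$. Thus $\gamma\mapsto\gamma^*$ is a bijection
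\begin{equation}\label{eqn ideal}
\calI(\bA,\bB)\longrightarrow\Hom(L_\bA,P^\bB)\,.
\end{equation}
The same holds for any two pairs.

Let $\gamma_0\in\TD(\bA,\bB)$ and $\delta_0\in\TD(\bB,\bA)$ be inverse to each other modulo $\calI$. By (\ref{eqn ideal}), they induce mutually inverse isomorphisms between $E_\bA$ and $E_\bB$. The lattices $L_\bA$ and $L_\bB$ have the same rank. So Lemma~\ref{lem lifting} provides an isomorphism $\Phi\colon L_\bA\to L_\bB$ that induces the same map $E_\bA\to E_\bB$ as $\gamma_0^*$. Then $\Phi-\gamma_0^*$ takes values in $P^\bB$, and $\Phi^{-1}-\delta_0^*$ takes values in $P^\bA$.

By (\ref{eqn ideal}), there are $\gamma\equiv\gamma_0$ and $\delta\equiv\delta_0$ modulo $\calI$ with $\gamma^*=\Phi$ and $\delta^*=\Phi^{-1}$. Now $\gamma\circ\delta-\mathrm{id}$ and $\delta\circ\gamma-\mathrm{id}$ lie in $\calI$ and induce the zero map. By (\ref{eqn ideal}) again, both are zero.
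\end{proof}

\begin{corollary}\label{cor unitary}
With Notation~\ref{not unitary}, let $e$ be the sum of the block idempotents of $kX$ of positive defect. Then $(X,e)$ and $(N,1)$ are functorially equivalent over $\ZZ$.
\end{corollary}

\begin{proof}
For $g\in X\smallsetminus N$, the group $N\cap gNg^{-1}$ has order prime to $p$. So $kX$ is the direct sum of $kN$ and a projective $(kN,kN)$-bimodule, and $k[X/N]$ is the direct sum of $k$ and a projective $kX$-module. Inducing the latter decomposition from the diagonal of $X\times X$ shows that $kX\otimes_{kN}kX$ is the direct sum of $kX$ and a projective bimodule. As $kX(1-e)$ is a projective bimodule, the two pairs are stably functorially equivalent over $\ZZ$.

The table shows that $kX$ has $q+1$ blocks of defect zero. Hence $kXe$ has $q^2(q+1)-(q+1)=|T|$ simple modules, as does $kN$. By a theorem of Brauer, the elementary divisors of the Cartan matrix of $kN$ are the numbers $|C_U(y)|$ with $y\in T$. If $a$ generates $\FF_{q^2}^\times$ and $y=\diag(a,1,a^{-q})$, then this number is $1$ for $q>2$, and $2$ for $q=2$. So Theorem~\ref{thm lifting} applies.
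\end{proof}

\begin{remark}
The same proof applies to the principal $2$-block of a Suzuki group $\mathrm{Sz}(q)$ and its Brauer correspondent. Both have $q-1$ simple modules, and the Sylow normalizer is a Frobenius group. These two blocks have non-isomorphic centers in characteristic zero \cite{Cl}, so they are not perfectly isometric. By \cite{BP} they are not $p$-permutation equivalent. Thus functorial equivalence over $\ZZ$ is strictly weaker than $p$-permutation equivalence.
\end{remark}

The following lemma is the virtual form of a construction of Marcus \cite{Mar}.

\begin{lemma}\label{lem functorial wreath}
Let $n$ be prime to $p$. If $(G,e)$ and $(H,f)$ are functorially equivalent over $\ZZ$, then so are $(G\wr C_n,e^{\otimes n})$ and $(H\wr C_n,f^{\otimes n})$.
\end{lemma}

\begin{proof}
Let $M$ be a bounded complex of $p$-permutation $(kGe,kHf)$-bimodules that are projective on either side, and let $[M]$ be the alternating sum of its terms. With the Koszul sign rule, $M^{\otimes n}$ is a complex of modules for $(G\times H)\wr C_n$. Let $M\wr C_n$ be the complex obtained by inducing it to $(G\wr C_n)\times(H\wr C_n)$. Since $p\nmid n$, its terms are again $p$-permutation bimodules that are projective on either side. If $M'$ is a second such complex, composable with $M$, then reordering the tensor factors gives
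\[
(M\wr C_n)\otimes_{k[H\wr C_n]}(M'\wr C_n)\cong(M\otimes_{kH}M')\wr C_n\,.
\]
Moreover $kGe\wr C_n\cong k[G\wr C_n]e^{\otimes n}$. It therefore suffices to show that $[M\wr C_n]$ depends only on $[M]$.

The class $[M\wr C_n]$ depends only on the $\ZZ/2\ZZ$-graded bimodule underlying $M$. By the Krull--Schmidt theorem, two complexes with the same class become isomorphic as $\ZZ/2\ZZ$-graded bimodules after adding suitable contractible complexes. So let $Z$ be contractible. Then $(M\oplus Z)^{\otimes n}=M^{\otimes n}\oplus Z'$, where $Z'$ is contractible over $(G\times H)^n$. Averaging a contraction over $C_n$ shows that $Z'$ is contractible over $(G\times H)\wr C_n$. Hence $[(M\oplus Z)\wr C_n]=[M\wr C_n]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%% SECTION 5 %%%%%%%%%%%%%%%%%%%%%

\section{The inequalities of Malle and Navarro}\label{sec MN}

Both constructions in this section exploit the inequality $\kk(Y)>\kk(U)$ from Lemma~\ref{lem seed}.

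\begin{theorem}\label{thm MN1}
Let $p$ be any prime and let $Y$ be as in Lemma~\ref{lem seed}. For $j\ge0$, the solvable group $Y_j:=Y\wr W_j$ has a unique $p$-block $B_j$. If $D_j$ is a defect group of $B_j$, then for every real number $c$ one has
\[
\lim_{j\to\infty}\ \frac{\kk(B_j)}{\kk_0(B_j)^c\cdot\kk(D_j')}=\infty\,.
\]
In particular, {\rm(\ref{eqn MN1})} is false for every prime.
\end{theorem}

\begin{proof}
We have $Y_0=Y$ and $Y_{j+1}=Y_j\wr C_p$. By induction $O_{p'}(Y_j)=1$, so Remark~\ref{rem standard}(b) applies, with $D_j=U\wr W_j$. Corollary~\ref{cor wreath} and Lemma~\ref{lem seed} give
\[
\kk_0(B_j)=2p^{j+1}\quad\text{and}\quad[D_j:D_j']=\kk_{p'}(D_j)=p^{j+2}\,.
\]
Set $a_j:=\kk(Y_j)$ and $b_j:=\kk(D_j)$. Then $a_{j+1}=\varphi(a_j)$ and $b_{j+1}=\varphi(b_j)$, and $a_0>b_0>p^2-1$. The derivative of
\[
\frac{\varphi(y)}{y^{3/2}}=\frac{y^{p-3/2}+(p^2-1)y^{-1/2}}{p}
\]
has the sign of $(2p-3)y^{p-1}-(p^2-1)$. So this function increases for $y\ge p^2-1$. By induction, $a_j>b_j>p^2-1$ and $a_{j+1}/b_{j+1}\ge(a_j/b_j)^{3/2}$ for all $j$. Finally, $\kk(D_j')\le p^{j+2}b_j$ by Remark~\ref{rem standard}(a). Altogether,
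\[
\frac{\kk(B_j)}{\kk_0(B_j)^c\cdot\kk(D_j')}\ \ge\ \frac{(a_0/b_0)^{(3/2)^j}}{(2p^{j+1})^c\,p^{j+2}}\,,
\]
and the right hand side tends to infinity.
\end{proof}

The second inequality is more delicate, because $\lk(B_j)$ also grows doubly exponentially. For $p=2$ we slow down its growth by means of the outer automorphism of $Y=\SL_2(3)$. We then adjoin a module with many regular orbits, in order to keep the full factor $7/5=\kk(Y)/\kk(U)$ for each copy of $Y$.

\begin{notation}\label{not MN2}
Let $p=2$, $j\ge0$ and $n:=2^j$. Set $H:=\GL_2(3)\wr W_j$. The subgroup $Y^n=\SL_2(3)^n$ is normal in $H$, and $\Pi:=H/Y^n\cong C_2\wr W_j$ has order $2^{2n-1}$. Let $V$ be the direct sum of $6n$ copies of a faithful $\FF_2\Pi$-module $V_0$, and set
\[
G_j:=V\rtimes H\,.
\]
\end{notation}

\begin{lemma}\label{lem MN2}
The solvable group $G_j$ has a unique $2$-block $B$. Let $D$ be a defect group of $B$.

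\smallskip
{\rm (a)} One has $\kk(B)/\kk(D)\ge\frac89\bigl(\frac75\bigr)^n$.

\smallskip
{\rm (b)} One has $\lk(B)=c_j$, where $c_0=2$ and $c_{i+1}=c_i(c_i+1)/2$.
\end{lemma}

\begin{proof}
The subgroup $V\times Y^n$ is normal in $G_j$, with quotient the $2$-group $\Pi$. So it contains all elements of odd order. In particular $O_{2'}(G_j)\le O_{2'}(V\times Y^n)=1$, and Remark~\ref{rem standard}(b) applies.

\smallskip
(a) Since $\kk(Y)=7$, Remark~\ref{rem standard}(a) gives
\[
\kk(B)\ge\frac{\kk(V\times Y^n)}{|\Pi|}=\frac{7^n|V|}{|\Pi|}\,.
\]
We may take $D=V\rtimes S$, where $S$ is a Sylow $2$-subgroup of $H$. Then $S\cap Y^n=U^n$ and $S/U^n\cong\Pi$. Every $\lambda\in\Irr(V)$ extends to its stabilizer $V\rtimes S_\lambda$. Therefore
\[
\kk(D)=\sum_\lambda\kk(S_\lambda)\,,
\]
where $\lambda$ runs through representatives of the $\Pi$-orbits on $\Irr(V)$.

There are at most $|V|/|\Pi|$ regular orbits. For each of them $S_\lambda=U^n$, so it contributes $5^n$. A non-trivial element of $\Pi$ fixes at most half of $\Irr(V_0)$, hence at most $2^{-6n}|V|$ elements of $\Irr(V)$. So there are at most $2^{-6n}|\Pi||V|$ other orbits. Each of them contributes at most $5^n|\Pi|$, by Remark~\ref{rem standard}(a). As $|\Pi|^3=2^{6n-3}$, we obtain
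\[
\kk(D)\le\frac{5^n|V|}{|\Pi|}\bigl(1+2^{-6n}|\Pi|^3\bigr)=\frac98\cdot\frac{5^n|V|}{|\Pi|}\,.
\]

\smallskip
(b) The elements of odd order of $G_j$ lie in $Y^n$, which commutes with $V$. So $\lk(B)$ is the number of $H$-classes of such elements. The group $\GL_2(3)$ has exactly two classes of elements of odd order. Hence $\lk(B)$ is the number of $W_j$-orbits on the colorings of $2^j$ points with two colors. An orbit of $W_{i+1}=W_i\wr C_2$ is an unordered pair of orbits of $W_i$, possibly equal. This gives the recursion.
\end{proof}

\begin{theorem}\label{thm MN2}
For $j\ge5$, the unique $2$-block $B$ of $G_j$ and its defect group $D$ satisfy
\[
\frac{\kk(B)}{\lk(B)\cdot\kk(D)}\ \ge\ \frac89\Bigl(\frac74\Bigr)^{2^{j-5}}>1\,.
\]
In particular, {\rm(\ref{eqn MN2})} is false for $p=2$, and it remains false if its right hand side is multiplied by any constant.
\end{theorem}

\begin{proof}
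The numbers $c_0,\ldots,c_5$ are $2$, $3$, $6$, $21$, $231$ and $26796$. On the other hand $(7/5)^{16}>217$, so that
\[
(7/5)^{32}>47089>46893=\tfrac74\,c_5\,.
\]
Since $c_{i+1}\le c_i^2$, it follows that $(7/5)^{2^j}/c_j\ge(7/4)^{2^{j-5}}$ for $j\ge5$. Now apply Lemma~\ref{lem MN2}.
\end{proof}

\begin{remark}
In \cite[Section~2]{KLLS} the inequalities (\ref{eqn MN1}) and (\ref{eqn MN2}) are conjectured for saturated fusion systems, with $\kk(B)$, $\kk_0(B)$ and $\lk(B)$ replaced by the numbers that the weight conjectures predict. As recalled there, these predictions are correct for $p$-solvable groups. So the fusion systems of $Y_j$ and $G_j$, for large $j$, disprove both parts of that conjecture.
\end{remark}

%%%%%%%%%%%%%%%%%%%%% SECTION 6 %%%%%%%%%%%%%%%%%%%%%

\section{The main theorem}\label{sec main}

We now turn to the picky and subnormalizer conjectures. The {\em subnormalizer} $\Sub_G(x)$ of an element $x\in G$ is the subgroup generated by all $g\in G$ such that $\langle x\rangle$ is subnormal in $\langle x,g\rangle$. The following known fact shows that the two conjectures agree on picky elements.

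\begin{lemma}\label{lem subnormalizer}
If $x$ is picky and lies in the Sylow $p$-subgroup $P$ of $G$, then $\Sub_G(x)=N_G(P)$.
\end{lemma}

\begin{proof}
The subgroup $\langle x\rangle$ is subnormal in $N_G(P)$, so $N_G(P)\le\Sub_G(x)$. Conversely, suppose that $\langle x\rangle$ is subnormal in $K=\langle x,g\rangle$. Then $x\in O_p(K)$. Since $x$ is picky, $O_p(K)\le P$. Conjugating by $g$ gives $x\in gPg^{-1}$, and so $g\in N_G(P)$.
\end{proof}

\begin{notation}\label{not main}
We keep Notation~\ref{not unitary}. Let $A=\langle z\rangle$ be a cyclic $p$-group, possibly trivial, and let $n$ be prime to $p$. Set
\[
G:=(X\times A)\wr C_n,\qquad P:=(U\times A)^n,\qquad x:=(rz,t,\ldots,t)\in P\,.
\]
The Sylow $p$-subgroups of $G$ are the products of Sylow $p$-subgroups of the $n$ factors. Each of $r$ and $t$ lies in only one Sylow $p$-subgroup of $X$. Hence $x$ is picky, and
\[
N_G(P)=(N\times A)\wr C_n\,.
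\]

Let $H\in\{X,N\}$, and let $\theta=(\theta_1\times\lambda_1,\ldots,\theta_n\times\lambda_n)$ be an irreducible character of $(H\times A)^n$. We call $\theta$ {\em admissible} if $\theta_i(t)\neq0$ for all $i$ and $s(\theta_i)\neq0$ for some $i$. We call it {\em degenerate} if it is admissible and
\begin{equation}\label{eqn degenerate}
\sum_{i=1}^n\lambda_i(z)\,s(\theta_i)=0\,.
\end{equation}
Finally, we set
\[
d(H):=\frac1n\sum_{\theta\text{ degenerate}}|C_\theta|^2\,.
\]
\end{notation}

\begin{lemma}\label{lem difference}
One has $|\Irr^x(G)|-|\Irr^x(N_G(P))|=d(N)-d(X)$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem wreath}(b) to $H\times A$, with $g=rz$ and $h=t$. If $\theta$ is not admissible, then every term of $\sigma(\theta)$ vanishes, by Lemma~\ref{lem slopes}(a). If $\theta$ is admissible, then $\sigma(\theta)$ is the product of the non-zero number $\prod_i\theta_i(t)$ with the left hand side of (\ref{eqn degenerate}). Therefore
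\[
|\Irr^x((H\times A)\wr C_n)|=\frac1n\sum_{\theta\text{ admissible}}|C_\theta|^2\ -\ d(H)\,.
\]
By Lemma~\ref{lem slopes}(b), there is a bijection $\Irr^t(X)\to\Irr^t(N)$ under which the characters of slope $0$ correspond. It induces a $C_n$-equivariant bijection between the two sets of admissible tuples. So the first term on the right is the same for $H=X$ and for $H=N$.
\end{proof}

\begin{proposition}\label{prop fewer}
If $A=1$ and $n=q+1$, then $|\Irr^x(G)|<|\Irr^x(N_G(P))|$.
\end{proposition}

\begin{proof}
Consider first an admissible tuple for $N$. Suppose that it has $m$ entries of slope $1$ and $m'$ entries of slope $1/(1-q^2)$, so that $0<m+m'\le q+1$. By Lemma~\ref{lem slopes}(d), it is degenerate only if $m'=m(q^2-1)$. This forces $m+m'\ge q^2>q+1$, which is impossible. Thus $d(N)=0$.

For $X$, choose a tuple with one entry of slope $0$, one entry of slope $1$, and $q-1$ entries of slope $1/(1-q)$. It exists by Lemma~\ref{lem slopes}, and it is degenerate. Thus $d(X)>0$, and Lemma~\ref{lem difference} gives the result.
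\end{proof}

\begin{remark}\label{rem example}
For $q=2$ the group $X$ is solvable, of order $648$, and $n=3$. Each of $X$ and $N$ has $9$ characters of slope $0$ and $12$ of non-zero slope. So there are $21^3-9^3=8532$ admissible tuples, and $12$ of them are constant. Hence
\[
|\Irr^x(N_G(P))|=\frac{8532-12}{3}+3\cdot12=2876\,.
\]
The non-zero slopes for $X$ are $1$, $-1$, $-1/3$ and $1/3$, with multiplicities $3$, $6$, $1$ and $2$. They are $2$-adic units, so a degenerate tuple has exactly one entry of slope $0$. It follows that $d(X)=9\cdot2\cdot(3\cdot6+1\cdot2)=360$, and that $|\Irr^x(G)|=2516$.
\end{remark}

\begin{proposition}\label{prop more}
If $q=p^2$, $|A|=p$ and $n=p+1$, then $|\Irr^x(G)|>|\Irr^x(N_G(P))|$.
\end{proposition}

\begin{proof}
Let $H\in\{X,N\}$ and let $\theta$ be an admissible tuple. For a $p$-th root of unity $\zeta$, let $m_\zeta$ be the number of indices $i$ with $s(\theta_i)\neq0$ and $\lambda_i(z)=\zeta$, and let $s_\zeta$ be the sum of the corresponding slopes. The $s_\zeta$ are rational, so (\ref{eqn degenerate}) holds if and only if they are all equal.

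By Lemma~\ref{lem slopes}(b), $s_\zeta\equiv m_\zeta$ modulo $q\ZZ_{(p)}$. Moreover $0\le m_\zeta\le p+1<q$. So if $\theta$ is degenerate, then all $m_\zeta$ are equal. Their sum lies between $1$ and $p+1$, hence they are all equal to $1$. Thus $\theta$ is degenerate if and only if the following conditions hold:

\smallskip
(i) exactly one entry has slope $0$;

\smallskip
(ii) the other $p$ entries have the same slope and pairwise distinct $\lambda_i$.

\smallskip
By (i), such a tuple has trivial stabilizer in $C_n$. Writing $m_H(s)$ for the number of irreducible characters of $H$ of slope $s$, we obtain
\[
d(H)=(q+1)^2\,p\cdot p!\cdot\sum_{s\neq0}m_H(s)^p\,.
\]
For both groups, the numbers $m_H(s)$ with $s\neq0$ add up to $M:=(q+1)q^2$. By Lemma~\ref{lem slopes}(c), each $m_X(s)$ with $s\neq0$ is at most $M/2$. Hence
\[
\sum_{s\neq0}m_X(s)^p\le(M/2)^{p-1}M\le M^p/2\,.
\]
By Lemma~\ref{lem slopes}(d),
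\[
m_N(1)^p=M^p(1-q^{-2})^p\ge M^p(1-p\,q^{-2})>M^p/2\,.
\]
Thus $d(N)>d(X)$, and Lemma~\ref{lem difference} gives the result.
\end{proof}

\begin{theorem}\label{thm main}
Let $p$ be any prime.

\smallskip
{\rm (a)} The picky conjecture and the subnormalizer conjecture are false for $p$. If $p=2$, they are false for solvable groups.

\smallskip
{\rm (b)} Let $G$ run through the finite groups, $P$ through their Sylow $p$-subgroups, and $x$ through the picky elements in $P$. Then the ratio $|\Irr^x(G)|/|\Irr^x(N_G(P))|$ takes arbitrarily large values and arbitrarily small positive values.

\smallskip
{\rm (c)} Let $q$ be a power of $p$, let $G=\GU_3(q)\wr C_{q+1}$, and let $b$ be the sum of the block idempotents of $kG$ of maximal defect. Let $P$ and $x$ be as in Notation~\ref{not main}. Then $(G,b)$ and $(N_G(P),1)$ are functorially equivalent over $\ZZ$, and every character in $\Irr^x(G)$ belongs to $b$, but $|\Irr^x(G)|<|\Irr^x(N_G(P))|$.
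\end{theorem}

\begin{proof}
Part~(a) follows from Proposition~\ref{prop fewer} and Lemma~\ref{lem subnormalizer}, since $\GU_3(2)\wr C_3$ is solvable.

If $x$ is picky in $G$, then $(x,\ldots,x)$ is picky in $G^m$, and the ratio in (b) is raised to the $m$-th power. So (b) follows from Propositions~\ref{prop fewer} and~\ref{prop more}.

For (c), let $n=q+1$ and let $e$ be as in Corollary~\ref{cor unitary}. A defect group is an intersection of two Sylow $p$-subgroups. So every block of $kX$ has defect zero or maximal defect. Since $p\nmid n$, it follows that $b=e^{\otimes n}$. The functorial equivalence now comes from Corollary~\ref{cor unitary} and Lemma~\ref{lem functorial wreath}. A character in $\Irr^x(G)$ lies over an admissible tuple, and no entry of such a tuple has defect zero. So this character belongs to $b$. The inequality is Proposition~\ref{prop fewer}.
\end{proof}

\end{document}
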